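# Scattering, blow-up and the self-similar threshold for the cubic wave equation with general data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duyckaerts and Negro proved a scattering/threshold/blow-up trichotomy for an explicit two-parameter family of solutions of the focusing cubic wave equation on $\mathbb R^{1+3}$. We extend it to all data of finite conformal energy, with no symmetry or size assumption. In particular, generic solutions either scatter or blow up, and the critical norm of every global non-scattering solution tends to infinity. For radial data we prove that every such solution converges to a self-similar solution, and we find the exact growth of its critical norm.

## 1. Introduction

We study real solutions of
$$\partial_t^2u-\Delta u=u^3,\qquad t\ge0,\ x\in\mathbb R^3. \tag{1}$$
Write $\mathbf u=(u,\partial_tu)$, $r=|x|$, $u_\pm=\max(\pm u,0)$ and $\mathcal H^\nu=\dot H^\nu\times\dot H^{\nu-1}$, with $\|v\|_{\dot H^\nu}=\||D|^\nu v\|_2$. The data $f=\mathbf u(0)$ lie in the conformal energy space
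$$\Sigma=\{(u_0,u_1):\ u_0,\ \langle x\rangle\nabla u_0,\ \langle x\rangle u_1\in L^2\}\subset\mathcal H^0\cap\mathcal H^1 .$$
We divide $\Sigma$ into three sets:

- $\mathcal B$: the solution blows up in finite positive time.
- $\mathcal S$: it is global and scatters to a free wave in $\mathcal H^{1/2}$.
- $\mathcal T$: it is global and does not scatter.

### Previous results

Duyckaerts and Negro [DN, Theorem 1] treated the data $\big(2X(1+r^2)^{-1},\,4Y(1+r^2)^{-2}\big)$, for which (1) reduces to an ODE. They found a function $\beta$ such that the solution scatters for $-\beta(-X)<Y<\beta(X)$ and blows up outside the closure of this interval. At the endpoints it is global, its $\mathcal H^{1/2}$ norm diverges, and it approaches $\pm\sqrt2/t$ inside the light cone. They made four conjectures about general global solutions.

The role of $\sqrt2/t$ was observed numerically in [BZ]. For the hyperboloidal Cauchy problem, Donninger and Zenginoğlu [DZ] constructed a codimension-four manifold of solutions converging to it. Dodson and Lawrie [DL] proved that radial solutions bounded in $\mathcal H^{1/2}$ scatter. Infinitely many radial self-similar solutions were constructed in [BBMW].

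Recent work treats the stability of given solutions [KL, SSW]; classification results at finite-time blow-up are surveyed in [Z]. I know of no earlier description of the threshold for (1) with general large data, even radial data.

### New results

Fix $\psi\in\Sigma$ whose free evolution $\psi_L$ is positive almost everywhere in $\{t>0\}$. Any $\psi=(0,\psi_1)\in\Sigma$ with $\psi_1>0$ will do.

**Theorem 1 (no symmetry).**

(a) For each $f\in\Sigma$, either the whole line $f+\mathbb R\psi$ lies in $\mathcal B$, or there are real numbers $\beta_-(f)\le\beta_+(f)$ such that
$$f+Y\psi\in\begin{cases}\mathcal S&\text{if }\beta_-(f)<Y<\beta_+(f),\\ \mathcal T&\text{if }Y=\beta_\pm(f),\\ \mathcal B&\text{otherwise.}\end{cases}$$

(b) The sets $\mathcal S$ and $\mathcal B$ are open, and $\mathcal T=\partial\mathcal B$. Hence $\mathcal S\cup\mathcal B$ is open and dense.

(c) The set $\mathcal U=\{\beta_-<\beta_+\}$ is open, and $\beta_\pm$ are continuous on it. The sets $\mathcal M_\pm=\{f\in\mathcal U:\beta_\pm(f)=0\}$ are topological hypersurfaces with $\mathcal S$ on one side and $\mathcal B$ on the other. Their union is open and dense in $\partial\mathcal S$, and
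$$\mathcal M_\pm=\{f\in\mathcal T:\ \|u_\mp(t)\|_{4}=o(t^{-1/4})\}.$$

**Theorem 2 (no symmetry).** If $f\in\mathcal T$, then $\|u(t)\|_{\dot H^{1/2}}\to\infty$. Moreover, for large $T$,
$$c_0\log T\le\int_0^T\!\!\int u^4\,dx\,dt\le C_f\log T,$$
where $c_0>0$ is an absolute constant.

A *profile* is a nonzero bounded solution of
$$W''+W^3/\sinh^2y=0\quad(y>0),\qquad W=O(y)\ \text{ as }y\to0. \tag{2}$$
It has a limit $c_W$ at infinity. The function $S_W=r^{-1}W(\operatorname{artanh}(r/t))\mathbf 1_{r<t}$ is a self-similar solution inside the cone. The profile $\sqrt2\tanh y$ gives $\sqrt2/t$.

**Theorem 3 (radial classification).** For every radial $f\in\mathcal T$ there is a profile $W$ with the following properties.

(a) $r(u-S_W)\to0$ uniformly as $t-r\to\infty$, and $t^{1-3/p}\|u(t)-S_W(t)\|_{p}\to0$ for $2<p<6$.

(b) $\|\mathbf u(t)\|_{\mathcal H^{1/2}}^2=(8c_W^2+o(1))\log t$, and $c_W^2\ge2$.

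(c) There is a free wave $v$, with $\mathbf v(0)\notin\mathcal H^{1/2}$, such that $\|\mathbf u(t)-\mathbf v(t)\|_{\mathcal H^\nu}=O(t^{1/2-\nu})$ for $\frac12<\nu\le1$.

(d) $W=\pm\sqrt2\tanh y$ if and only if $f\in\mathcal M_\pm$.

Conversely, every profile arises from some radial $f\in\mathcal T$.

The family of [DN] consists of lines as in Theorem 1, with $\beta_+=\beta(X)$ and $\beta_-=-\beta(-X)$. The case $\beta_-=\beta_+$ also occurs, by Theorem 3 applied to the sign-changing profiles of [BBMW]. Theorem 1 holds with the same proof in the radial subspace. So an open dense part of the boundary of the radial scattering set consists of solutions converging to $\pm\sqrt2/t$.

For radial data in $\Sigma$, Theorem 3 settles the following parts of the conjectures in [DN]:

- Conjecture 1, except for its $L^{3/2}$ assertion about $\partial_tu$.
- Conjecture 2, with a $C^0$ manifold and without identifying the type of blow-up.
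- Conjecture 3.
- Conjecture 4 for global solutions, with every exponent below $1/2$. This range is optimal.

The conjectures are stated in the larger space $\mathcal H^{1/2}\cap\mathcal H^1$, which is not treated here. I also do not claim smoothness of $\beta_\pm$ or blow-up rates for general data.

**Method.** Section 3 shows that $\int_0^T\!\int u^4=O(\log T)$ for every global solution. Section 4 shows that a solution lying strictly between two global solutions improves this to $o(\log T)$, which forces scattering. The classical tools are concavity [L, C], positivity of the fundamental solution [J, BS], and hyperbolic coordinates [T, BBMW]. Section 5 uses the dilation identity, as in [MZ], and the $r^p$-weighted fluxes of [DR].

## 2. Preliminaries

Equation (1) is locally well posed in $H^1\times L^2$. The energy $E=\frac12\|\nabla_{t,x}u\|_2^2-\frac14\|u\|_4^4$ is conserved, so a solution continues as long as $\|u(t)\|_4$ stays bounded. We have
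$$u=u_L+K(u^3),\qquad KF(t)=\int_0^t\frac{\sin((t-s)|D|)}{|D|}F(s)\,ds,$$
where $u_L$ is the free evolution of $f$. By Kirchhoff's formula, $K$ preserves positivity.

The estimate $\||D|^{-1}e^{it|D|}\|_{L^{4/3}\to L^4}\le C|t|^{-1/2}$ (see [St]) gives
$$\|KF(t)\|_4\le C_0\int_0^t\frac{\|F(s)\|_{4/3}}{(t-s)^{1/2}}ds,\qquad \|KF\|_{L^4_{t,x}}\le C\|F\|_{L^{4/3}_{t,x}}. \tag{3}$$
Since $\nabla u_0,u_1\in L^{4/3}$, it also gives $\|u_L(t)\|_4\le C_1\langle t\rangle^{-1/2}$ with $C_1=C\|f\|_\Sigma$.

By finite speed of propagation and positivity, each of the functions
$$\|u(t)\|_4,\qquad m_b(t):=\|u(t)\|_{L^4(r\ge t-b)},\qquad \|u_-(t)\|_4$$
satisfies
$$m(t)\le C_1t^{-1/2}+C_0\int_0^t(t-s)^{-1/2}m(s)^3\,ds. \tag{4}$$

**Lemma 4.** There is an absolute $\varepsilon_0>0$ with the following property. Let $m\ge0$ be continuous on $[0,T_+)$ and satisfy (4).

(a) If $C_1+\int_0^Tm^3<\varepsilon_0T^{1/4}$ for some $T<T_+$, then $\langle t\rangle^{1/2}m(t)$ is bounded on $[0,T_+)$.

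(b) If $T_+=\infty$ and $m$ is not $O(t^{-1/2})$, then
$$\liminf_{T\to\infty}\frac1{\log T}\int_1^T(t^{1/4}m)^k\,\frac{dt}t\ge(\varepsilon_0/4)^{k/3},\qquad k=3,4.$$

*Proof.* (a) By averaging, there is $T'\in[T/2,T]$ with $\int_0^{T'}(T'-s)^{-1/2}m^3ds\le4\varepsilon_0T'^{-1/4}$. For $s\le T'\le t$ we have $t-s\ge(T'-s)t/T'$. Also $\int_{T'}^t(t-s)^{-1/2}s^{-3/2}ds\le2(tT')^{-1/2}$. Hence $\kappa(t)=\sup_{T'\le s\le t}T'^{-1/4}s^{1/2}m(s)$ satisfies
$$\kappa(T')\le(2+4C_0)\varepsilon_0,\qquad \kappa\le(2+4C_0)\varepsilon_0+2C_0\kappa^3 .$$
For small $\varepsilon_0$, a continuity argument bounds $\kappa$.

(b) By (a), $F(T)=\int_0^Tm^3\ge\varepsilon_0T^{1/4}-C_1$ for all $T$. Integration by parts gives $\int_1^Tt^{-1/4}F'\,dt\ge\frac{\varepsilon_0}4\log T-C$, which is the case $k=3$. Hölder's inequality gives $k=4$. ∎

By the standard $\mathcal H^{1/2}$ theory, a global solution scatters if and only if $u\in L^4_{t,x}$. By Lemma 4(b), this is equivalent to $\|u(t)\|_4=O(t^{-1/2})$. Thus Lemma 4(b) proves the lower bound in Theorem 2. Lemma 4(a) and continuity of the flow show that $\mathcal S$ is open.

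**Lemma 5.** Let $J>0$ be $C^2$ on $[s_0,\infty)$ with $(J^2)''\ge5J'^2-C$, where $C>0$. Then $J'\le\sqrt{2C}$.

*Proof.* We have $2JJ''\ge3J'^2-C$. If $J'>\sqrt{2C}$ at some time, this persists, and $JJ''\ge\frac54J'^2$ afterwards. Then $J^{-1/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. ∎

## 3. The logarithmic upper bound

Let $u$ be global with data in $\Sigma$. In Sections 3, 5 and 6, constants may depend on $u$.

Put $w=ru$, $a=t+r$, $b=t-r$ and $\rho=a-b=2r$. Then
$$w_{ab}=\rho^{-2}(\Delta_\omega w+w^3). \tag{5}$$
Unlabelled norms and inner products are those of $L^2(S^2)$ with normalised measure. Set
$$A=\|w_a\|^2,\quad \underline A=\|w_b\|^2,\quad B=\rho^{-2}\|\nabla_\omega w\|^2,\quad V=\rho^{-2}\!\int_{S^2}w^4,\quad h=\tfrac12V-B .$$

We integrate differential identities only over bounded regions, where they are justified by approximation with smooth solutions. Indeed, on compact time intervals the nonlinear terms converge in $L^1_tL^2_x$. The linear energy inequality then gives convergence of the energies on bounded pieces of cones and hyperboloids.

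### The exterior region

Cutting off the data inside a large ball leaves data that are small in $\Sigma$. So $u$ agrees on some region $\{r\ge t+R\}$ with a small solution $\tilde u\in L^4_{t,x}$.

Apply the Penrose transform $t\pm r=\tan\frac{s\pm\theta}2$, $r\tilde u=U\sin\theta$ (see [DN, §2]). Then $U_{ss}-\Delta_{S^3}U+U=U^3$, with data small in $H^1(S^3)\times L^2(S^3)$. By energy conservation, $(U,U_s)$ stays bounded in this space. Hardy's inequality on $S^3$ and a change of variables give, for $\tilde u$,
$$\iint_{t\ge0}\big(\langle a\rangle^2A+B+V\big)\,da\,\frac{db}{\langle b\rangle^2}<\infty .$$
In the radial case, $\partial_\theta(U\sin\theta)$ is bounded in $L^2(0,\pi)$. Hence $|r\tilde u|\le C\sqrt{\sin\theta}\le C\langle b\rangle^{-1/2}$.

Choose a cone $r=t+R'$, with $R'>R$, on which the $a$-integral is finite. Translate time so that the data are given at $t_0=R'+1$. This cone becomes $\{b=1\}$, and
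$$u\in L^4(\{b\le1\}),\qquad\int_{b=1}(a^2A+B+V)\,da<\infty, \tag{6}$$
$$|w|\le C\langle b\rangle^{-1/2}\quad\text{for }b\le1,\text{ if }u\text{ is radial}. \tag{7}$$
We keep this normalisation in Sections 3, 5 and 6. It does not affect any of the asymptotic statements. Let $\mathcal D=\{a>b\ge1,\ t\ge t_0\}$.

**Proposition 6.** For large $L$,
$$\iint_{\mathcal D\cap\{a\le L\}}\Big(\frac abA+\frac ba\underline A+B+V\Big)\,da\,db\le C\log L. \tag{8}$$

Since $\iint u^4\,dx\,dt=8\pi\iint V\,da\,db$, this and (6) give the upper bound in Theorem 2 for every global solution.

*Proof.* Put $a=e^{\tau+y}$ and $b=e^{\tau-y}$. Equation (5) becomes
$$w_{\tau\tau}-w_{yy}=(\Delta_\omega w+w^3)/\sinh^2y .$$
Apart from a bounded set, $\mathcal D$ is $\{\tau\ge\tau_0,\ 0<y\le\tau\}$, where $\tau_0=\log t_0$. Define
$$E_1=\int_0^\tau\|w_\tau\|^2dy,\quad E_2=\int_0^\tau\Big(\|w_y\|^2+\frac{\|\nabla_\omega w\|^2}{\sinh^2y}\Big)dy,\quad E_3=\int_0^\tau\!\!\int_{S^2}\frac{w^4}{\sinh^2y}\,dy .$$
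The increment of $E_1+E_2-\frac12E_3$ is the flux $2\int(aA-h)\,da$ through the corresponding part of $\{b=1\}$. By (6), $E_1+E_2-\frac12E_3=O(1)$.

Also by (6), $\gamma(\tau)=\|w\|^2|_{y=\tau}$ is bounded. Let $\bar\gamma=\sup\gamma$ and
$$I(\tau)=1+\int_0^\tau\|w\|^2dy+2\int_{\tau_0}^\tau(\bar\gamma-\gamma).$$
Then $I'=2\int_0^\tau\langle w,w_\tau\rangle dy+2\bar\gamma-\gamma$. On differentiating again, the boundary term $2\langle w,w_\tau+w_y\rangle|_{y=\tau}=\gamma'$ cancels. Thus
$$I''=2(E_1-E_2+E_3)=6E_1+2E_2+O(1). \tag{9}$$
The function $J=\sqrt I\ge1$ satisfies $|J'|\le\sqrt{E_1}+\bar\gamma$, so $I''\ge5J'^2-C$. Lemma 5 gives $J'\le C$, and therefore $I'\le C\tau$.

Integrating (9) yields $\int_{\tau_0}^T(E_1+E_2+E_3)\,d\tau\le CT$. Since $da\,db=2ab\,d\tau\,dy$ and $\tau\le\log a$, this proves (8). ∎

## 4. Proof of Theorem 1

**Step 1: $\mathcal B$ is open.** This is Cazenave's argument [C]. For a global solution, $J=(1+\|u\|_2^2)^{1/2}$ satisfies
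$$(J^2)''=6\|u_t\|_2^2+2\|\nabla u\|_2^2-8E,\qquad |J'|\le\|u_t\|_2 .$$
Let $e=\|\nabla_{t,x}u\|_2^2$. Lemma 5 gives $\int_0^Te\le C(1+T)$, uniformly for global solutions with data in a bounded set. Since $e'=2\int u^3u_t\le Ce^2$, Gronwall's lemma bounds $e$ on $[0,T]$ with the same uniformity. By continuity of the flow, a limit of data of global solutions gives a global solution.

**Step 2: comparison.** Let $0\le q\in L^\infty([0,T];L^2)$. By (3), $z\mapsto K(qz)$ is dominated by a Volterra operator with kernel $C(t-s)^{-1/2}$. Its Neumann series therefore converges on $L^4([0,T]\times\mathbb R^3)$. For $z$ in this space,
$$z-K(qz)\ge0\quad\Longrightarrow\quad z\ge z-K(qz)\ge0. \tag{10}$$

Let $u$ and $v$ have data $f+Y\psi$ and $f+Y'\psi$, with $Y<Y'$. Then $d=v-u$ satisfies
$$d=d_L+K(qd),\qquad d_L=(Y'-Y)\psi_L,\qquad q=u^2+uv+v^2\ge\tfrac14d^2 .$$
Hence $d\ge d_L>0$ as long as both solutions exist.

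Let $\mathcal I(f)=\{Y:f+Y\psi\notin\mathcal B\}$. This set is closed by Step 1. It is an interval, because a solution lying between two global solutions has bounded $L^4_x$ norm on bounded time intervals.

Its length is bounded independently of $f$. To see this, fix a nonzero $0\le\zeta\in C_c^\infty(\{t>0\})$. If $u$ and $v$ are global, then
$$\tfrac14\iint\zeta^6d^3\le\iint d\,(\partial_t^2-\Delta)\zeta^6\le C\Big(\iint\zeta^6d^3\Big)^{1/3}.$$
Since $d\ge(Y'-Y)\psi_L$, this bounds $Y'-Y$.

**Step 3: interior points of $\mathcal I(f)$ scatter.** Let $u<v$ be global solutions as in Step 2. We claim that
$$\text{for every }\varepsilon>0\text{ there is }0\le g\in L^4(\mathbb R_+\times\mathbb R^3)\text{ with }u\le g+\varepsilon d. \tag{11}$$

Since $v\ge u$, we have $q\ge3u_+^2$, so
$$d\ge d_L+3K(u_+^2d). \tag{12}$$
We also use the elementary inequality
$$u^3\le2g^3+\tfrac32u_+^2(u-g)\qquad(u\in\mathbb R,\ g\ge0). \tag{13}$$
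It is trivial for $u\le0$. For $u>0$, the right side minus the left side equals $\frac12(u-2g)^2(u+g)$.

First we prove (11) for one large value $\varepsilon=\Lambda$. Because $d_L>0$ almost everywhere, dominated convergence shows that $g_0=(u_L-\Lambda d_L)_+$ tends to zero in $L^4_{t,x}$ as $\Lambda\to\infty$. For large $\Lambda$, the contraction principle and (3) give $0\le g\in L^4_{t,x}$ with $g=g_0+2K(g^3)$. By (12) and (13), the function $z=g+\Lambda d-u$ satisfies $z\ge K(\frac32u_+^2z)$. So $z\ge0$ by (10).

Next suppose that $u\le g+\varepsilon d$. Then (13) and (12) give
$$u\le|u_L|+2K(g^3)+\tfrac{3\varepsilon}2K(u_+^2d)\le\big(|u_L|+2K(g^3)\big)+\tfrac\varepsilon2d .$$
The bracket is nonnegative and lies in $L^4_{t,x}$ by (3). Thus $\varepsilon$ can be halved indefinitely, which proves (11).

By (11) and Section 3, applied to both $u$ and $v$,
$$\|u_+\|_{L^4([0,T]\times\mathbb R^3)}\le C_\varepsilon+C\varepsilon(\log T)^{1/4},$$
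with $C$ independent of $\varepsilon$. If $Y$ is interior to $\mathcal I(f)$, there is also a global solution below $u$, and the same argument applies to $-u$. Then $\int_0^T\!\int u^4=o(\log T)$, and $u$ scatters by Lemma 4(b).

The endpoints of $\mathcal I(f)$ do not scatter, because $\mathcal S$ is open. This proves (a). Each point of $\mathcal T$ is an endpoint on its line and hence a limit of points of $\mathcal B$. This proves (b).

**Step 4: proof of (c).** The set $\mathcal U=\mathcal S+\mathbb R\psi$ is open. Let $f_n\to f\in\mathcal U$. Each interior point of $\mathcal I(f)$ belongs to $\mathcal I(f_n)$ for large $n$. By the length bound, $\beta_\pm(f_n)$ are bounded, and by Step 1 their limit points lie in $\mathcal I(f)$. Hence $\beta_\pm(f_n)\to\beta_\pm(f)$.

Since $\beta_\pm(f+Y\psi)=\beta_\pm(f)-Y$, the sets $\mathcal M_\pm$ are continuous graphs over $\mathcal U\cap\psi^\perp$. By (a) they separate $\mathcal S$ from $\mathcal B$, and $\mathcal M_+\cup\mathcal M_-=\mathcal U\cap\partial\mathcal S$.

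If $f\in\partial\mathcal S\setminus\mathcal U$, then $\mathcal I(f)=\{0\}$. Take $f_n\in\mathcal S$ tending to $f$. The same compactness argument gives $\beta_+(f_n)\to0$. So the points $f_n+\beta_+(f_n)\psi\in\mathcal M_+$ tend to $f$, which proves density.

If $f\in\mathcal M_+$, then $u$ lies above a scattering solution, so $\|u_-(t)\|_4=O(t^{-1/2})$. Conversely, let $f\in\mathcal T$ with $\|u_-(t)\|_4=o(t^{-1/4})$. The hypothesis of Lemma 4(a) holds for $\|u_-\|_4$ with some large $T$. By continuity it also holds for $\|\tilde u_-\|_4$, where $\tilde u$ has data $f-\varepsilon\psi$ and $\varepsilon>0$ is small. Since $\tilde u_+\le u_+$, the solution $\tilde u$ is global. Thus $\beta_-(f)<0=\beta_+(f)$. The case of $\mathcal M_-$ is symmetric. ∎

## 5. Divergence of the critical norm

We return to the setting of Section 3. Integrals in $a$ and $b$ are taken within $\mathcal D$. Let
$$M(b)=\int\rho A\,da,\qquad N(b)=\int\rho^2A\,da .$$

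**Proposition 7.** The function $M$ is bounded on $[1,\infty)$, $N$ is locally bounded, and $m_b(t)=O(t^{-1/2})$ for each fixed $b$. The limit $G(b)=\lim_{a\to\infty}w(a,b)$ exists in $L^2(S^2)$, and
$$\|w(a,b)-G(b)\|^2\le N(b)/\rho,\qquad\int_1^\infty b\|G'(b)\|^2db<\infty. \tag{14}$$
For $t_0\le b_0<b_1$,
$$N(b_1)\le N(b_0)+\limsup_{a\to\infty}\int_{b_0}^{b_1}\rho^2h(a,b)\,db. \tag{15}$$

*Proof.* Equation (5) gives $\partial_bA=\rho^{-2}\partial_a(\rho^2h)$ and $\partial_a\underline A=\rho^{-2}\partial_b(\rho^2h)$. These imply the energy and dilation identities
$$\partial_b(A-h)+\partial_a(\underline A-h)=0,\qquad\partial_b(aA-bh)+\partial_a(b\underline A-ah)=0 .$$
Their boundary terms on the axis cancel, since $A=\underline A$ there.

*Bound for $M$.* Let $\chi(a)$ equal $1$ for $a\le L$, equal $2-\log a/\log L$ on $[L,L^2]$, and vanish for $a\ge L^2$. Then $\int|\chi'|=1$, and (8) gives $\iint a|\chi'||h|\le C$. Put
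$$P_L(b)=\int\chi(A-h)\,da,\qquad M_L(b)=\int\chi\rho A\,da,$$
and let $1\le b_1\le L$.

Multiply the energy identity by $\chi$ and integrate over $\{b>b_1\}$:
$$P_L(b_1)=\iint_{b>b_1}|\chi'|(\underline A-h)+O(\mathbf 1_{b_1<t_0}).$$
The last term comes from the initial slice. The integral is at least $-C/L$, so $b_1P_L(b_1)\ge-C$.

Multiply the dilation identity by $\chi$, integrate over $\{b<b_1\}$, and use (6):
$$M_L(b_1)+b_1P_L(b_1)+\iint_{b<b_1}|\chi'|\,b\underline A\le C. \tag{16}$$
All three terms are bounded below. Each is therefore bounded, uniformly in $b_1$ and $L$. Letting $L\to\infty$ gives $M\le C$.

*Decay near the light cone.* Fix $b_1$ and consider the strip $\mathcal R=\{1\le b\le b_1,\ a\ge2\max(b_1,t_0)\}$. Equation (5) gives
$$\tfrac12V=\tfrac12\partial_a\partial_b\|w\|^2-h-\langle w_a,w_b\rangle .$$
Multiply by $\chi$ and integrate over $\mathcal R$. We bound the three terms on the right from above.

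- The first contributes at most $\frac12\int|\chi'|\|w(a,b_1)\|^2da+O(1)$. This is $o(\log L)$, because $M(b_1)<\infty$ implies $\|w(a,b_1)\|^2=o(\log a)$.
- The second contributes at most $\int_1^{b_1}P_L\,db+O(1)=O(1)$.
- The third contributes $O(\sqrt{\log L})$. This follows from Cauchy–Schwarz, (8), and $\iint_{\mathcal R}\frac abA\le2\int_1^{b_1}M\,db$.

Together with (6), this gives $\int^Tm_{b_1}^4dt=o(\log T)$. Lemma 4(b) yields $m_{b_1}=O(t^{-1/2})$.

*Bound for $N$.* We have $\partial_b(\rho^2A)+2\rho A=\partial_a(\rho^2h)$. Multiplying by $\chi$ and using (6),
$$\int\chi\rho^2A(a,b_1)\,da\le C+\iint_{b<b_1}|\chi'|\rho^2V\le C+\frac C{\log L}\int_{t_0}^{L^2}t\,m_{b_1}(t)^4dt\le C(b_1).$$
So $N$ is locally bounded. Integrating the same identity with a sharp cutoff in $a$ gives (15).

Cauchy–Schwarz gives the existence of $G$ and the first part of (14). The averages $G_L(b)=\int|\chi'|w(a,b)\,da$ converge locally uniformly to $G$. By (16), $\int_1^{b_1}b\|G_L'\|^2db\le C$. Lower semicontinuity gives the second part of (14). ∎

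**End of the proof of Theorem 2.** Suppose $\|u(t_n)\|_{\dot H^{1/2}}$ is bounded for some $t_n\to\infty$. We show that $u$ scatters.

*Step 1: $G(b)\to0$.* Extend $w=ru$ by zero to $r<0$. The map $u\mapsto w$ is bounded from $\dot H^\nu(\mathbb R^3)$ to $\dot H^\nu(\mathbb R;L^2(S^2))$ for $\nu=0,1$. By interpolation, at $t=t_n$,
$$\iint\frac{\|w(t,r)-w(t,r')\|^2}{|r-r'|^2}\,dr\,dr'\le C .$$
Restrict to $r=t-b$ and $r'=t+b'$, with $1\le b\le b_1$ and $b\le b'\le2b$. Since $\int_t^{2t}\|w\|^4dr\le Ct^2m_1(t)^4\le C$, we have $\int_b^{2b}\|w(t,t+b')\|^2db'\le C\sqrt b$ for large $n$. It follows that
$$\int_1^{b_1}\|w(t_n,t_n-b)\|^2\,\frac{db}b\le C,$$
with $C$ independent of $b_1$. Hence $\int_1^\infty\|G\|^2db/b<\infty$. With (14), this says that $s\mapsto G(e^s)$ is in $H^1$, so $\|G(b)\|\to0$.

*Step 2: the region $r\ge\delta t$.* The Gagliardo–Nirenberg inequality on the sphere is
$$\int_{S^2}w^4\le C\|w\|^2\big(\|\nabla_\omega w\|^2+\|w\|^2\big). \tag{17}$$
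It shows that $\rho^2h\le C\|w\|^4$ when $\|w\|$ is small. By (14) and (15), $N(b)=o(b)$.

Fix $\delta\in(0,\frac12)$. By (14), $\|w\|\to0$ uniformly in $\{r\ge\delta t\}$ as $b\to\infty$. There (17) gives $V\le o(1)(B+\rho^{-2})$. The integral of $B+\rho^{-2}$ over this region up to time $T$ is $O_\delta(\log T)$, by (8). Bounded values of $b$ are covered by Proposition 7. Therefore
$$\int^T\!\!\int_{r\ge\delta t}u^4=o(\log T). \tag{18}$$

*Step 3: the region $r<\delta t$.* The Hölder, Sobolev and Hardy inequalities give
$$t^{-1/2}\|u\|_{L^4(r<\delta t)}^2\le C\sqrt\delta\,\|u\|_{L^6(r<t/2)}^2\le C\sqrt\delta\int_0^{t/2}(A+\underline A+B)\,dr .$$
By (8), the time integral up to $T$ is at most $C\sqrt\delta\log T$.

Let $\mu=t^{1/4}\|u(t)\|_4$. Combining the last bound with (18) and Cauchy–Schwarz, and then letting $\delta\to0$, gives $\int^T\mu^2dt/t=o(\log T)$. Since $\int^T\mu^4dt/t=O(\log T)$, we get $\int^T\mu^3dt/t=o(\log T)$. By Lemma 4(b), $u$ scatters. ∎

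## 6. Radial solutions

**Lemma 8.** There are at most countably many profiles. Each satisfies $|c_W|\ge\sqrt2$. The only nonnegative profile is $\sqrt2\tanh y$.

The bound on $c_W$ and the function $\phi_1$ below appear in [BBMW]. We give a short proof of all three statements.

*Proof.* The solutions of the ODE that are $O(y)$ at zero are the solutions $U_k$, $k\in\mathbb R$, of
$$U(y)=ky-\int_0^y(y-s)\frac{U(s)^3}{\sinh^2s}\,ds .$$
They are global with $|U_k|\le|k|y$, because $2U'^2+U^4/\sinh^2y$ is nonincreasing. In the norm $\sup|U|/y$, the linearised equation is of Volterra type, with kernel bounded by the integrable function $Cs^3/\sinh^2s$. By the analytic implicit function theorem, $k\mapsto U_k'(\infty)$ is real analytic. Its derivative at $k=0$ is $1$, so its zeros are discrete. Every profile corresponds to such a zero.

A profile satisfies $W'(y)=\int_y^\infty W^3/\sinh^2s\,ds$. So $c=c_W$ exists, and it determines $W$ by Gronwall's lemma. In particular $c\ne0$, and we may assume $c>0$. Let $(y_0,\infty)$ be the largest half-line on which $W>0$. Put
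$$\phi_1=W'\sinh y,\qquad\phi_2=W'\cosh y-W/\sinh y .$$
Then $\phi_1>0$ on $(y_0,\infty)$, and differentiation gives
$$\phi_1''=\Big(1-\frac{3W^2}{\sinh^2y}\Big)\phi_1,\qquad\phi_2''=\Big(1+\frac{2-3W^2}{\sinh^2y}\Big)\phi_2 .$$
Thus $(\phi_1\phi_2'-\phi_1'\phi_2)'=2\phi_1\phi_2/\sinh^2y$. This Wronskian vanishes at $0$ and at $\infty$, and so does $\phi_2$. By Sturm's argument, there is no subinterval of $(y_0,\infty)$ on which $\phi_2\ne0$ and at both ends of which $\phi_2\to0$.

If $y_0=0$, it follows that $\phi_2\equiv0$, which gives $W=\sqrt2\tanh y$. If $y_0>0$, then $W$ changes sign and $\phi_2(y_0)>0$. In that case $\phi_2\ge0$ on $(y_0,\infty)$. Since $e^y\phi_2\to c^3-2c$, we get $c\ge\sqrt2$. ∎

### Proof of Theorem 3

Let $f\in\mathcal T$ be radial. Now $\rho^2h=w^4/2$, so (15) gives
$$N(b)\le N(t_0)+\tfrac12\int_{t_0}^bG^4 .$$
The bounds on $M$ and $N$ give, whenever $\rho\le\rho_1$,
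$$|w(a,b)-G(b)|\le\sqrt{N(b)/\rho_1}+C\sqrt{\log(\rho_1/\rho)}. \tag{19}$$
By (14), $G(\lambda b)-G(\lambda)\to0$ as $\lambda\to\infty$, locally uniformly in $b>0$.

**Step 1: $G$ is bounded.** Otherwise choose $b_n\to\infty$ with $g_n=|G(b_n)|=\max_{[1,b_n]}|G|\to\infty$. Then $N\le b_ng_n^4$ on $[b_n/2,b_n]$. Apply (19) with $\rho_1=b_ng_n^4$. It shows that $w/G(b_n)\to1$ uniformly on the rectangle $[2b_n,3b_n]\times[b_n/2,b_n]$. Integrating $w_{ab}=w^3/\rho^2$ over this rectangle gives $g_n^3\le Cg_n$, a contradiction.

Hence $N(b)\le Cb$, and (19) becomes
$$|w-G(b)|\le\begin{cases}C\sqrt{b/\rho},&\rho\ge b,\\ C+C\sqrt{\log(b/\rho)},&\rho\le b,\end{cases}\qquad\text{where }\frac\rho b=e^{2y}-1. \tag{20}$$

**Step 2: $e=E_1+E_2$ is bounded.** By (20), $\int_0^\tau w^2dy=\int_0^\tau G(e^s)^2ds+O(1)$. So $I$ is the sum of a Lipschitz function and a bounded function. Consequently
$$\int_{-1}^1(1-|s|)\,I''(\tau+s)\,ds=I(\tau+1)-2I(\tau)+I(\tau-1)=O(1).$$
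By (9), $\int_\tau^{\tau+1}e\le C$. The bound $w^2\le yE_2$ and Hardy's inequality give
$$\int_0^\tau\frac{w^6}{\sinh^4y}\,dy\le CE_2^3. \tag{21}$$
Therefore $e'\le Ce^2+(w_\tau+w_y)^2|_{y=\tau}$. The last term is integrable by (6). Gronwall's lemma, started at a point of $[\tau-1,\tau]$ where $e\le C$, bounds $e(\tau)$.

With (20), we conclude that for large $t$,
$$|w|\le C\sqrt{r/t}\qquad\text{in }\{b\ge1\}. \tag{22}$$

**Step 3: convergence.** Let $\lambda_n\to\infty$ with $G(\lambda_n)\to c$. By Step 2 and Arzelà–Ascoli, a subsequence of $w(\lambda_na,\lambda_nb)$ converges locally uniformly in $\{0<b<a\}$ to a bounded function $W$.

For large $a$, integrating (5) gives
$$w(a,b)=G(b)+w(a,1)-G(1)-\int_a^\infty\!\!\int_1^b\frac{w^3}{(a'-b')^2}\,db'\,da' .$$
After rescaling, dominated convergence yields
$$W(a,b)=c-\int_a^\infty\!\!\int_0^b\frac{W^3}{(a'-b')^2}\,db'\,da'. \tag{23}$$

This equation has at most one bounded solution. Indeed, for two such solutions, $\eta(\sigma)=\sup_{b/a\le\sigma}|W_1-W_2|$ satisfies
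$$\eta(\sigma)\le C\int_0^\sigma\frac{|\log s|}{(1-s)^2}\,\eta(s)\,ds\qquad(\sigma<1),$$
so $\eta=0$. Since (23) is scale invariant, $W$ depends only on $y=\frac12\log(a/b)$. It solves the ODE in (2) and tends to $c$ at infinity. By (22), $|W|\le C\sqrt y$. Thus $W''$ is integrable near zero, and $W=O(y)$. So $W$ is zero or a profile.

The limit points of $G$ at infinity form an interval. By Lemma 8 they also form a countable set. Hence $G$ has a limit $c$, and $w(\lambda a,\lambda b)\to W$ locally uniformly as $\lambda\to\infty$.

The convergence $w-W(y)\to0$ as $b\to\infty$ is uniform in $y$: use (22) for small $y$ and (20) for large $y$. Dominated convergence with (22), together with (7) in the exterior, gives the $L^p$ statement in (a).

If $W=0$, then $\|u(t)\|_4=o(t^{-1/4})$, and $u$ scatters by Lemma 4(b). So $W$ is a profile, and (a) is proved.

By (a), $\|u_-(t)\|_4=o(t^{-1/4})$ if and only if $W\ge0$. Theorem 1(c) and Lemma 8 now give (d).

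**Step 4: proof of (b) and (c).** Use (21) for $r<t/2$, and the boundedness of $w$ for $r\ge t/2$. This gives $\int_T^{2T}\!\int u^6\le CT^{-2}$. By (a), we also have $\|u^3\|_{\dot H^{-1}}\le C\|u\|_{18/5}^3\le Ct^{-1/2}$. Interpolating,
$$\int_T^{2T}\|u^3\|_{\dot H^{\nu-1}}\,dt\le CT^{1/2-\nu},\qquad0\le\nu\le1 .$$
Duhamel's formula gives a free wave $v$ with the rates in (c). It also gives $\|\mathbf u(t)\|_{\mathcal H^0}^2\le Ct$.

Since $w$ is bounded, integrating (5) defines $G(b)=\lim_{a\to\infty}w(a,b)$ for all real $b$, with
$$G'(b)=w_b(a,b)+\int_a^\infty\frac{w^3}{(a'-b)^2}\,da'. \tag{24}$$
For $b\le1$, take $(a,b)$ on the initial slice. The integral is then $O(\langle b\rangle^{-5/2})$ by (7). Since $f\in\Sigma$, this and (14) give $\int_{\mathbb R}\langle b\rangle G'^2<\infty$. Moreover $G(-\infty)=0$ and $G(+\infty)=c$.

Write $\delta_\ell G=G(\cdot+\ell)-G$. As $\ell\to\infty$,
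$$\|\delta_\ell G\|_{L^2(\mathbb R)}^2=c^2\ell+o(\ell). \tag{25}$$
Indeed, the region $|b|\le2\ell$ contributes $c^2\ell+o(\ell)$ by dominated convergence. The rest is at most $\ell^2\int_{|b|>\ell}G'^2=o(\ell)$.

Write the free wave with data $\mathbf u(t)$ at time $t$ as $(s,r)\mapsto r^{-1}\big(F_t(s-r)-F_t(s+r)\big)$, with $F_t\in H^1(\mathbb R)$. By Plancherel's theorem, $\|\mathbf u(t)\|_{\mathcal H^\nu}^2=8\pi\|F_t\|_{\dot H^\nu}^2$. In particular,
$$\|\mathbf u(t)\|_{\mathcal H^{1/2}}^2=8\int_0^\infty\|\delta_\ell F_t\|_2^2\,\frac{d\ell}{\ell^2}. \tag{26}$$
By (24), $F_t'(b)=w_b(2t-b,b)\to G'(b)$ almost everywhere. So $G$ represents $v$ in the same way, and the Duhamel bounds read
$$\|F_t'-G'\|_2^2\le C/t,\qquad\|F_t\|_2^2\le Ct .$$

The range $\ell>t$ therefore contributes $O(1)$ to (26), and $\int_0^t\|\delta_\ell(F_t-G)\|_2^2\,\ell^{-2}d\ell=O(1)$. With (25) and Lemma 8, this proves (b). Formula (26) for $v$, together with (25), shows that $\mathbf v(0)\notin\mathcal H^{1/2}$. This completes (c).

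**Step 5: every profile occurs.** Let $W$ be a profile and let $T$ be large. On $\{t\ge T,\ b\ge1\}$, put $w=W(y)$. On $\{t\ge T,\ b\le1\}$, solve
$$w(a,b)=c_Wb_++W(\tfrac12\log a)-c_W+\int_a^\infty\!\!\int_b^1\frac{w^3}{(a'-b')^2}\,db'\,da' .$$
Here $W(\frac12\log a)-c_W=O(a^{-1})$, and its derivative is $O(a^{-2})$. On the ball $\sup a^{1/2}|w-c_Wb_+|\le1$, the double integral is $O(a^{-1})$ and has Lipschitz constant $O(1/T)$. The contraction principle gives a solution.

The two pieces agree on the characteristic $b=1$. So $u=w/r$ is a locally Lipschitz weak solution of (1) for $t\ge T$. For $b<0$, the integral equation gives $w=O(a^{-1})$ and $w_a,w_b=O(a^{-2})$. Hence $\mathbf u(T)\in\Sigma$, and $\mathbf u$ is bounded in $H^1\times L^2$ on bounded time intervals. By uniqueness in this class, $u$ is the solution with these data. It is global and equals $S_W$ for $t-r\ge1$. It is therefore not in $L^4_{t,x}$, and its profile is $W$. ∎
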